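\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newcommand{\Real}{\mathbb R}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\abs}[1]{|#1|}
\newcommand{\grad}{\nabla}
\newcommand{\K}{\mathcal K}
\newcommand{\qb}{\overline q}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Large Data Intermediate Asymptotics for Energy-Supercritical Patlak-Keller-Segel Models with Degenerate Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Patlak-Keller-Segel models in $\Real^d$, $d\ge3$, with Newtonian or Bessel attraction and diffusion $\Delta u^m$ in the energy-supercritical range $1<m<2d/(d+2)$.
Without any smallness or symmetry assumption, we prove that every solution either blows up before a time which depends only on its mass and second moment, or is global and converges to the Barenblatt solution at a quantitative rate.
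In particular, there is no blow up in infinite time, global existence is stable under perturbation, and threshold solutions blow up in finite time.
For the Newtonian potential the exponent $2d/(d+2)$ cannot be increased.
The proof combines a monotonicity formula at fixed time with a De Giorgi iteration on the concentrated part of the solution.
\end{abstract}

\section{Introduction}
The Patlak-Keller-Segel (PKS) models \cite{Patlak,KS} describe a population which diffuses while drifting up the gradient of a signal that it produces. With degenerate diffusion, the parabolic-elliptic version reads
\begin{equation}\label{eq:PKS}
\left\{
\begin{array}{l}
u_t+\grad\cdot(u\grad\K\ast u)=\Delta u^m,\\
u(0)=u_0\in X:=L^1_+(\Real^d;(1+\abs{x}^2)dx)\cap L^\infty(\Real^d).
\end{array}\right.
\end{equation}
Here $d\ge3$ and $\K$ is the fundamental solution of $-\Delta+\kappa$, that is, the Newtonian potential if $\kappa=0$ and a Bessel potential if $\kappa>0$. The flow conserves the mass $M=\norm{u_0}_1$ and dissipates the free energy
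\[
F(u)=\frac1{m-1}\int u^m\,dx-\frac12\int u\,\K\ast u\,dx .
\]

When $1<m<2-2/d$, two behaviors are well understood. Solutions with negative free energy blow up in finite time, and solutions which are small in the scale-invariant space $L^{\qb}$, $\qb=(2-m)d/2$, are global and decay \cite{Sugiyama,BianLiu}. Small solutions approach the Barenblatt solution of $u_t=\Delta u^m$. This was shown for the Bessel potential by Luckhaus and Sugiyama \cite{LS06,LS07}, and for general kernels, with rates, by Bedrossian \cite{Bedrossian}. The convergence theorems of \cite{Bedrossian} apply to any solution which decays in $L^\infty$ at the self-similar rate. The decay itself is proved there only for small data in this range, and it is suggested that large data call for a non-perturbative theory. The purpose of this work is to supply such a theory.

The question is whether a global solution can do anything other than spread. The answer depends on the \emph{energy-critical} exponent $m=2d/(d+2)$, at which $\qb=m$. For $2d/(d+2)\le m\le2-2/d$ and $\kappa=0$ there are stationary solutions of finite mass, and they provide sharp thresholds for data below the ground state \cite{BCL,CLW,CW,KNO}. For $m<2d/(d+2)$ there is no ground state, and both the mass and the free energy are too weak to control concentration. A priori, a global solution could carry a spike of vanishing mass and unbounded height forever. Blow up in infinite time does occur for linear diffusion, at the critical mass in the plane \cite{BCM} and for non-integrable data in high dimensions \cite{NaitoSenba}. Large data convergence to the heat kernel is known for regular kernels \cite{CGYZ,KarchSoga}, but those equations do not form singularities.

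We show that in the whole range $1<m<2d/(d+2)$ every global solution of \eqref{eq:PKS} spreads like the Barenblatt solution. The closest analogue we know is the theorem of Souplet \cite{Souplet} for the supercritical semilinear heat equation (see also \cite{CDZ}). That result rests on the weighted energy of Giga and Kohn \cite{GigaKohn}, and we know of no counterpart of this energy for \eqref{eq:PKS}.

We write $\norm{\cdot}_p$ for the $L^p(\Real^d)$ norm, $M_2(f)=\int\abs{x}^2f\,dx$, and $B_r(x)$ for the open ball. Unless stated otherwise, constants $C$ and the constants implied by $\lesssim$ depend only on $d$ and $m$. In particular they do not depend on $\kappa$; note that $0<\K\lesssim\abs{x}^{2-d}$ and $\abs{\grad\K}\lesssim\abs{x}^{1-d}$ uniformly in $\kappa$.

\subsection{Statement of Results}
We use the local theory of \cite{BRB}. For $u_0\in X$ there is a unique maximal weak solution $u\in C([0,T_+);L^1)$. For each $T<T_+$ it is bounded on $[0,T]\times\Real^d$, has bounded second moment, and satisfies $\grad u^m\in L^2((0,T)\times\Real^d)$. If $T_+<\infty$, then $\norm{u(t)}_\infty$ is unbounded as $t\nearrow T_+$. For $0\le s\le t<T_+$,
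\begin{equation}\label{ineq:EDI}
F(u(t))+\int_s^tD(u(t'))\,dt'\le F(u(s)),\qquad D(u)=\int\frac{\abs{\grad u^m-u\grad\K\ast u}^2}{u}\,dx.
\end{equation}
Set $\beta=(d(m-1)+2)^{-1}$, and let
\[
\mathcal U(t,x;M)=t^{-d\beta}\Big(C_M-\frac{(m-1)\beta}{2m}\abs{x}^2t^{-2\beta}\Big)_+^{\frac1{m-1}}
\]
be the Barenblatt solution of mass $M$. Throughout the paper we assume $u_0\not\equiv0$ and
\begin{equation}\label{cond}
d\ge3,\qquad 1<m<\frac{2d}{d+2},\qquad\kappa\ge0 .
\end{equation}

\begin{theorem}[Blow Up or Decay]\label{thm:decay}
Assume \eqref{cond}. There is a constant $C_\ast=C_\ast(d,m)$ with the following property. Let $u_0\in X$ and
\[
T_\ast=C_\ast\Big(M^{\frac1{\qb-1}}+M_2(u_0)^{\frac1{\qb+1-m}}\Big).
\]
Then either $T_+\le T_\ast$, or $T_+=\infty$ and
\begin{equation}\label{ineq:decay}
\norm{u(t)}_\infty\le C_\ast M^{2\beta}t^{-d\beta}\qquad\text{for all }t\ge T_\ast .
\end{equation}
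\end{theorem}

Together with the conditional results of \cite{Bedrossian}, this determines the asymptotics of all global solutions.

\begin{theorem}[Intermediate Asymptotics]\label{thm:IA}
Assume \eqref{cond}. Let $\sigma=1$ if $\kappa>0$, and let $\sigma\in(0,1]$ satisfy $\sigma<d(2-m)-2$ if $\kappa=0$. Then every global solution of \eqref{eq:PKS} satisfies, for $1\le p<\infty$ and $t\ge1$,
\[
t^{d\beta(1-\frac1p)}\norm{u(t)-\mathcal U(t;M)}_p\le C(u_0,\kappa,\sigma,p)\,t^{-\frac{\beta\sigma}p}.
\]
\end{theorem}

\begin{theorem}[Stability and Thresholds]\label{thm:threshold}
Assume \eqref{cond}.
\begin{itemize}
\item[(i)] The set of data with $T_+=\infty$ is open in $X$.
\item[(ii)] Let $\varphi\in X\setminus\{0\}$ and $\lambda_\ast=\inf\{\lambda>0:T_+(\lambda\varphi)<\infty\}$. Then $0<\lambda_\ast<\infty$, and the solution with data $\lambda_\ast\varphi$ blows up in finite time.
\end{itemize}
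\end{theorem}

\begin{remark}
For $\kappa=0$ and $2d/(d+2)<m\le2-2/d$, the Lane-Emden profiles are compactly supported stationary solutions \cite{BianLiu,BCL}, so Theorems \ref{thm:decay} and \ref{thm:IA} fail. We make no claim at the endpoints $m=1$ and $m=2d/(d+2)$.
\end{remark}

\begin{remark}
Both terms of $T_\ast$ scale like time under \eqref{def:scaling} below. Neither $T_\ast$ nor \eqref{ineq:decay} involves $\norm{u_0}_\infty$ or $F(u_0)$. We do not know whether the second moment can be omitted.
\end{remark}

\begin{remark}
Some restriction on the kernel is necessary. As noted in \cite{Bedrossian}, less singular kernels may have stationary solutions of large mass for any $m\in(1,2)$ \cite{Lions}.
\end{remark}

\subsection{Outline of Proof}
If $u$ solves \eqref{eq:PKS}, then
\begin{equation}\label{def:scaling}
u_T(t,x)=Tu\big(Tt,T^{\frac{2-m}2}x\big)
\end{equation}
solves \eqref{eq:PKS} with $\kappa T^{2-m}$ in place of $\kappa$. Its initial mass and second moment are $MT^{1-\qb}$ and $M_2(u_0)T^{m-1-\qb}$, which are small for large $T$. We must therefore show that a solution with small mass and second moment which survives until time $1$ is small in $L^\infty$ by then. This resembles Leray's eventual regularity for the Navier-Stokes equations \cite{Leray}, except that we have no smallness in a critical or subcritical norm. We use the survival of the solution instead. A concentration of small mass must quickly collapse or disperse, and collapse has been excluded.

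The first step, in \S\ref{sec:static}, makes this quantitative at fixed time. We show that if the energy of a density is small, then it is bounded in terms of the mass and the dissipation alone. The tool is a version of Pacard's monotonicity formula for the supercritical Lane-Emden equation \cite{Pacard}, adapted to densities which are not stationary. It is combined with a covering argument of the type used in \cite{CKN} and with Hedberg's inequality \cite{Hedberg}. Bounds of the energy by a power of the dissipation were used by Winkler \cite{Winkler} to prove blow up of radial solutions of the fully parabolic model.

The second step, in \S\ref{sec:DG}, splits the solution as $u=v+w$, loosely in the spirit of \cite{Calderon}. The part $v$ stays bounded, and $w$ starts from $(u-k)_+$. The diffusion felt by $w$ depends on $u$, so $w$ is not a gradient flow. However, its free energy becomes almost monotone after we add a truncated entropy. By the first step, this quantity would reach $-\infty$ before time $1$ if it ever became significantly negative. Hence $w$ dissipates little, and at some time most of its mass lies at low density. Raising $k$ slightly then halves the mass above level $k$, and a De Giorgi iteration removes that mass entirely. The theorems are deduced in \S\ref{sec:proofs}.

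\section{Preliminary Estimates}
Define
\[
n=\frac1{m-1},\qquad\alpha=\frac2{n-1},\qquad\gamma=d-2-2\alpha .
\]
The range of $m$ in \eqref{cond} is equivalent to $n>\frac{d+2}{d-2}$, and gives $0<\gamma<d-2$.

We call $w\in X\setminus\{0\}$ \emph{regular} if $w^m\in W^{1,1}_{loc}$ and $D(w)<\infty$. A weak solution is regular at almost every time. To a regular $w$ we associate the functions
\[
c=\K\ast w,\qquad P=(n+1)w^{m-1},\qquad g=(P-c)_+,\qquad V=\frac{\grad w^m}w-\grad c,
\]
with $V=0$ where $w=0$, and the quantities
\[
U=\int w^m,\quad W=\int wc,\quad E=U+W,\quad G=\int g^{n+1},\quad J=\int w\abs V,\quad D=\int w\abs V^2 .
\]
Thus $F=nU-W/2$ and $J\le(\norm w_1D)^{1/2}$. The potential $c$ is positive and lies in $C^1\cap W^{1,\infty}\cap W^{2,2}_{loc}$. Moreover,
\begin{equation}\label{ineq:Sob}
W=\int\abs{\grad c}^2+\kappa c^2\gtrsim\norm c_{2d/(d-2)}^2 .
\end{equation}
Since $w=-\Delta c+\kappa c$, we have
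\begin{equation}\label{eq:stress}
wV=\grad w^m+\grad\cdot\Sigma,\qquad\Sigma=\grad c\otimes\grad c-\tfrac12\big(\abs{\grad c}^2+\kappa c^2\big)\mathrm{Id}.
\end{equation}

The first lemma says that the pressure $P$ can exceed the potential only at the cost of dissipation.

\begin{lemma}\label{lem:g}
Let $w$ be regular. Then $w^m\lesssim wc+g^{n+1}$ pointwise and $\norm{g^{n+1}}_{d/(d-1)}\lesssim J$. If $\norm w_1\le1$, then with $\vartheta=\frac d{2(d+n)}<\frac12$,
\begin{equation}\label{ineq:G}
G\lesssim\norm w_1^{1-\vartheta}D^\vartheta\le\norm w_1+(\norm w_1D)^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
The first claim follows from $(n+1)w^m=wP\le wc+wg$ and Young's inequality, since $\frac1m+\frac1{n+1}=1$. Next, $g^{n+1}$ is a $C^1$ function of $(w^m,c)\in[0,\infty)\times(0,\infty)$, and the chain rule gives $\grad g^{n+1}=(n+1)g^nV$. As $g^n\le P^n\lesssim w$, the Sobolev inequality in $W^{1,1}$ gives the second claim. Interpolating it with $\int g^n\lesssim\norm w_1$ yields $G\lesssim\norm w_1^{(n+1)/(d+n)}J^{d/(d+n)}$, which implies \eqref{ineq:G}.
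\end{proof}

\begin{lemma}[Pohozaev inequality]\label{lem:Poh}
Let $w$ be regular. Then
\begin{equation}\label{ineq:Poh}
\int wV\cdot x\ge\frac{d-2}2W-dU\ge C^{-1}E-CG .
\end{equation}
In particular, $E\lesssim(M_2(w)D)^{1/2}+G$.
\end{lemma}
\begin{proof}
Since $w^m$, $\Sigma$ and $\abs xw\abs V$ are integrable, we may test \eqref{eq:stress} with $x$. This gives the first inequality, after dropping the term $\int\kappa c^2$. For the second, use $(n+1)U\le W+U^{1/m}G^{1/(n+1)}$ and $\frac d{n+1}<\frac{d-2}2$, followed by $U\lesssim W+G$ and Young's inequality.
\end{proof}

Weak solutions satisfy $u_t=\grad\cdot(uV)$, and hence the virial identity
\begin{equation}\label{eq:virial}
\frac12\frac d{dt}M_2(u)=-\int uV\cdot x .
\end{equation}

\begin{lemma}[Control of the energy]\label{lem:apriori}
If $\delta>0$ is small, $M+M_2(u_0)\le\delta$ and $T_+>1$, then $\int_0^1\norm{u(t)}_m^m\,dt\lesssim\delta^{1/2}$.
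\end{lemma}
\begin{proof}
Let $[0,T]\subset[0,1]$ be the maximal interval on which $M_2(u)\le1$. On this interval Lemmas \ref{lem:g} and \ref{lem:Poh} give $1+F^2\lesssim1+D$. The function $\phi(s)=\int_{-\infty}^s(1+r^2)^{\vartheta-1}dr$ is bounded because $\vartheta<1/2$, and
\[
D^\vartheta\lesssim1+(1+D)^{\vartheta-1}D\lesssim1+\phi'(F)D .
\]
By \eqref{ineq:EDI}, $F$ is non-increasing and $F'\le-D$ almost everywhere. Therefore $\int_0^TD^\vartheta dt\lesssim1$, and $\int_0^TG\,dt\lesssim\delta^{1/2}$ by \eqref{ineq:G}. Now \eqref{ineq:Poh} and \eqref{eq:virial} imply
\[
M_2(u(T))+\int_0^TE\,dt\lesssim\delta^{1/2}.
\]
For small $\delta$ this forces $T=1$.
\end{proof}

\section{Small Length-Scales}\label{sec:static}
Lemma \ref{lem:Poh} is not sufficient for the iteration, since the second moment of the concentrated part need not be comparable to its mass. In this section we remove the second moment from the estimate. The scale-invariant local energy is $r^{-\gamma}\int_{B_r}(w^m+wc)$.

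\begin{lemma}[Almost monotonicity]\label{lem:mono}
Let $w$ be regular. For $x\in\Real^d$ and $0<r\le1$,
\begin{equation}\label{ineq:mono}
r^{-\gamma}\int_{B_r(x)}wc\lesssim E+\int_r^4s^{-\gamma}\int_{B_s(x)}\big(s\,w\abs V+wg\big)\,dy\,\frac{ds}s .
\end{equation}
\end{lemma}
\begin{proof}
Fix a center $x'$ and a radius $R\in(0,1]$, and write $\rho=\abs{y-x'}$. We first show that
\begin{equation}\label{ineq:centered}
R^{-\gamma}\int_{B_{R/4}(x')}wc\lesssim E+\int_{B_2(x')}\big(\rho^{1-\gamma}w\abs V+\rho^{-\gamma}wg\big)\,dy,
\end{equation}
where we may assume that the right side is finite. Let $\nu=\min(1,\gamma/2)$, and let $\zeta$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
\omega(\rho)=\zeta(\rho)\,\gamma\int_\rho^\infty s^{-\gamma}\min(1,s/R)^\nu\,\frac{ds}s,\qquad\xi=(y-x')\,\omega(\rho),
\]
and
\[
f=-\rho\omega',\qquad\chi=\gamma\omega-f,\qquad h=-\rho\chi'=\rho^{1-\gamma}(\rho^\gamma f)' .
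\]
Then $\grad\cdot\xi=(2\alpha+2)\omega+\chi$. Since $\frac1{n+1}=\frac\alpha{2\alpha+2}$,
\[
\psi:=\frac{\grad\cdot\xi}{n+1}=\alpha\omega+\frac\chi{n+1},\qquad-\rho\psi'=\alpha f+\frac h{n+1}.
\]
The singularities of these weights at $\rho=0$ produce no boundary terms below, because $\gamma<d-2$ and $w$, $c$, $\grad c$ are bounded.

Testing \eqref{eq:stress} with $\xi$ gives
\[
\int wV\cdot\xi+\psi wP=\int\tfrac12\big(\abs{\grad c}^2+\kappa c^2\big)\grad\cdot\xi-\omega\abs{\grad c}^2+f(\partial_\rho c)^2 .
\]
We subtract $\int\psi wc=\int\psi(\abs{\grad c}^2+\kappa c^2)+\psi'c\,\partial_\rho c$ and obtain
\[
\int wV\cdot\xi+\psi w(P-c)=\int\frac{\chi\abs{\grad c}^2+\kappa c^2\,\grad\cdot\xi}{2\alpha+2}+f(\partial_\rho c)^2-\psi'c\,\partial_\rho c .
\]
Put $A=c/\rho$ and $S=\partial_\rho c+\alpha A$. The last two terms of the integrand equal
\[
fS^2-\alpha fAS+\frac h{n+1}(AS-\alpha A^2).
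\]
Since $2\rho^{2\alpha+1}AS=\partial_\rho(\rho^{2\alpha}c^2)$, a radial integration by parts gives $\int fAS=-\frac12\int hA^2$. Using $\frac\alpha2-\frac\alpha{n+1}=\frac1{n+1}$, we arrive at
\begin{equation}\label{eq:Pacard}
\int wV\cdot\xi+\psi w(P-c)=\int\frac{\chi\abs{\grad c}^2+\kappa c^2\,\grad\cdot\xi}{2\alpha+2}+fS^2+\frac h{n+1}(A^2+AS).
\end{equation}

On $\{1<\rho<2\}$ all the weights are bounded. By \eqref{ineq:Sob}, this region contributes $O(E)$ to every term of \eqref{eq:Pacard} other than $\int wV\cdot\xi$. On $\{\rho<1\}$ we have
\[
f=\gamma\rho^{-\gamma}\min(1,\rho/R)^\nu,\qquad h=\nu f\,\mathbf 1_{\{\rho<R\}},\qquad\chi=\int_\rho^1h\,\frac{ds}s\ge0,\qquad0\le\psi\lesssim\omega\le\rho^{-\gamma}.
\]
There $0\le h\le f$ and $A^2+AS\ge\frac12(A^2-S^2)$, so the last two terms in \eqref{eq:Pacard} add up to at least $hA^2/(2n+2)$. The integrand on the right of \eqref{eq:Pacard} is therefore non-negative on $\{\rho<1\}$. On $\{\rho<R/2\}$, each of $\chi$, $h$ and $\grad\cdot\xi$ is $\gtrsim R^{-\gamma}$. Since $P-c\le g$, we conclude that
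\[
R^{-\gamma}\int_{B_{R/2}(x')}\abs{\grad c}^2+(\kappa+R^{-2})c^2
\]
is bounded by a constant times the right side of \eqref{ineq:centered}. Testing $w=-\Delta c+\kappa c$ with $c$ times a cutoff function now proves \eqref{ineq:centered}.

If $r\ge1/8$, then \eqref{ineq:mono} is trivial. Otherwise take $R=8r$ and average \eqref{ineq:centered} over $x'\in B_r(x)$, noting that $B_r(x)\subset B_{R/4}(x')$ and $B_2(x')\subset B_3(x)$. For $\ell\in\{\gamma,\gamma-1\}$ and $y\in B_3(x)$, since $\ell<d$,
\[
\frac1{\abs{B_r}}\int_{B_r(x)}\abs{y-x'}^{-\ell}dx'\lesssim\max(r,\abs{y-x})^{-\ell}\lesssim\int_{\max(r,\abs{y-x})}^4s^{-\ell}\,\frac{ds}s .
\]
Fubini's theorem gives \eqref{ineq:mono}.
\end{proof}

\begin{proposition}[Small energies are controlled by the dissipation]\label{prop:static}
There is $\eta=\eta(d,m)>0$ such that every regular $w$ with $E\le\eta$ satisfies $E\lesssim J+G$.
\end{proposition}
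\begin{proof}
Let $\eta\le1$; the implicit constants are independent of $\eta$ until it is fixed at the end. We may assume $J\le1$. By Lemma \ref{lem:g}, the measure
\[
d\mu=\big(w\abs V+g^{(n+1)d/(d-1)}\big)dy
\]
has total mass $\lesssim J$. We claim that for any $x\in\Real^d$ and $r>0$,
\begin{equation}\label{claim}
\sup_{s\ge r}s^{-\gamma}\mu(B_s(x))\le\eta\quad\Longrightarrow\quad\Theta:=\sup_{s\ge r}s^{-\gamma}\int_{B_s(x)}(w^m+wc)\lesssim\eta^{1/2}.
\end{equation}
Indeed, $\Theta$ is finite, and radii $s\ge1$ contribute at most $E\le\eta$. For $s\ge r$, H\"older's inequality gives
\[
s^{-\gamma}\int_{B_s(x)}g^{n+1}\lesssim\eta^{1/2}s^{1-\gamma/d},\qquad
s^{-\gamma}\int_{B_s(x)}wg\lesssim\Theta^{1/m}\big(\eta^{1/2}s^{1-\gamma/d}\big)^{1-1/m}.
\]
The powers of $s$ on the right are positive. Applying Lemma \ref{lem:mono} at each radius in $[r,1]$, together with $w^m\lesssim wc+g^{n+1}$, we find $\Theta\lesssim\eta^{1/2}+\Theta^{1/m}(\eta^{1/2})^{1-1/m}$. This proves \eqref{claim}.

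Let $\Omega$ be the set of points $x$ such that $\mu(B_s(x))>\eta s^\gamma$ for some $s>0$, and let $r(x)$ be the supremum of these radii. The function $r(x)$ is bounded. Moreover $\mu(B_{r(x)}(x))=\eta r(x)^\gamma$, and \eqref{claim} applies with $r=r(x)$. By the Vitali covering lemma there are disjoint balls $B_{r_j}(x_j)$, $r_j=r(x_j)$, whose fivefold dilates cover $\Omega$. Hence
\begin{equation}\label{ineq:bad}
\int_\Omega wc\lesssim\eta^{1/2}\sum_jr_j^\gamma\le\eta^{-1/2}\mu(\Real^d)\lesssim\eta^{-1/2}J .
\end{equation}

If $x\notin\Omega$, then \eqref{claim} applies with every $r>0$. Since $(d-\gamma)/m=2+\alpha$, H\"older's inequality gives $\int_{B_s(x)}w\lesssim\eta^{1/(2m)}s^{d-2-\alpha}$ for all $s>0$. Let $\mathcal M$ be the Hardy-Littlewood maximal operator. For any $R>0$,
\[
c(x)\lesssim\int_0^\infty s^{1-d}\int_{B_s(x)}w\,dy\,ds\lesssim R^2\mathcal Mw(x)+\eta^{1/(2m)}R^{-\alpha}.
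\]
Optimizing in $R$ and using $\alpha/(2+\alpha)=m-1$, we get $c(x)\lesssim\eta^{\frac{2-m}{2m}}(\mathcal Mw(x))^{m-1}$. The maximal theorem in $L^m$ and \eqref{ineq:bad} now give
\[
W\lesssim\eta^{\frac{2-m}{2m}}U+\eta^{-1/2}J .
\]
Since $U\lesssim W+G$, the proposition follows for small $\eta$.
\end{proof}

We will use the result in the following form.

\begin{lemma}\label{lem:two}
If $\delta>0$ is small and $w$ is regular with $\norm w_1+M_2(w)\le\delta$, then
\[
E\lesssim\norm w_1+(\norm w_1D)^{1/2}\quad\text{if }D\le1,\qquad E\lesssim(\delta D)^{1/2}\quad\text{if }D\ge1 .
\]
\end{lemma}
\begin{proof}
Lemmas \ref{lem:g} and \ref{lem:Poh} give $E\lesssim\delta+(\delta D)^{1/2}$, which settles the case $D\ge1$. If $D\le1$, the same bound gives $E\le\eta$, and we apply Proposition \ref{prop:static} and \eqref{ineq:G}.
\end{proof}

\section{Removal of Concentrations}\label{sec:DG}
In this section we work with the regularized problem
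\begin{equation}\label{eq:reg}
u_t+\grad\cdot(u\grad\K\ast u)=\Delta(u+\varepsilon)^m,\qquad0<\varepsilon\le\tfrac12,
\end{equation}
with non-negative data in $C_c^\infty$. It is uniformly parabolic, so solutions are smooth and decay like Gaussians for as long as they are bounded. No constant will depend on $\varepsilon$. With $a=m(u+\varepsilon)^{m-1}$ and $c_u=\K\ast u$, the equation reads
\begin{equation}\label{eq:nondiv}
u_t=\grad\cdot(a\grad u)-\grad c_u\cdot\grad u+u(u-\kappa c_u).
\end{equation}
By the maximum principle,
\begin{equation}\label{ineq:ODE}
\norm{u(s)}_\infty\le k\quad\Longrightarrow\quad\norm{u(t)}_\infty\le\frac k{1-k(t-s)}\quad\text{for }s\le t<s+\frac1k .
\end{equation}

\begin{proposition}[Eventual regularity]\label{prop:reg}
There is $\delta=\delta(d,m)>0$ with the following property. If $u$ is a bounded solution of \eqref{eq:reg} on $[0,1]$ with mass $M$ and
\begin{equation}\label{hyp}
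M+\sup_{0\le t\le1}M_2(u(t))+\int_0^1\norm{u(t)}_m^m\,dt\le\delta,
\end{equation}
then $\norm{u(1)}_\infty\lesssim M^{2\beta}$.
\end{proposition}

For the rest of the section $u$ satisfies \eqref{hyp}, and $\delta$ is decreased finitely many times.

Given $t_0\in[0,1/2]$ and $k\in(0,1/4]$, let $v$ solve
\[
v_t=\grad\cdot(a\grad v)-\grad c_u\cdot\grad v+v(v-\kappa c_u),\qquad v(t_0)=\min(u(t_0),k),
\]
where $a$ and $c_u$ are still computed from $u$. By comparison with $0$, with $u$ and with the solution of $z'=z^2$, the function $v$ exists on $[t_0,1]$ and satisfies
\begin{equation}\label{ineq:v}
0\le v\le u,\qquad v\le\frac k{1-k(t-t_0)}\le\frac13 .
\end{equation}
Subtracting from \eqref{eq:nondiv}, we find that $w=u-v$ solves
\begin{equation}\label{eq:w}
w_t=\grad\cdot(a\grad w-w\grad c_u)+vw,\qquad w(t_0)=(u(t_0)-k)_+ .
\end{equation}
In particular $\norm{w(t)}_1\le2\norm{w(t_0)}_1$.

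Suppose that $w(t_0)\not\equiv0$. Equation \eqref{eq:w} is linear and uniformly parabolic, and its data are Lipschitz with compact support. Thus for $t>t_0$ the function $w$ is smooth, lies between two Gaussians, and has derivatives with Gaussian decay, locally uniformly in time. This justifies the computations below and shows that $w(t)$ is regular. From now on $c,P,V,g,U,W,E,J,D$ refer to $w(t)$. Lemma \ref{lem:two} applies to $w(t)$ because $w\le u$.

Let $\Psi\in C^2(0,\infty)$ be defined by $\Psi(s)=s\log s$ for $s\le1$ and $\Psi''(s)=s^{m-4}$ for $s\ge1$. Since $m<2$,
\begin{equation}\label{ineq:Psi}
\Psi'\le2,\qquad-s\log_+(1/s)\le\Psi(s)\le2s,\qquad0\le s\Psi'(s)-\Psi(s)\lesssim\min(s,1).
\end{equation}
The corrected free energy is
\[
H(t)=F(w(t))+4\int\Psi(w(t))\,dx .
\]

\begin{lemma}[Dissipation of the concentrated part]\label{lem:H}
On $(t_0,1]$ we have $H'\le-\frac14D+C\norm w_1$.
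\end{lemma}
\begin{proof}
Let $b=\grad\K\ast v$. It satisfies $\norm b_\infty\lesssim\norm v_1+\norm v_\infty\lesssim1$. With $a_0=mw^{m-1}$, the flux in \eqref{eq:w} is $wV+(a-a_0)\grad w-wb$. Multiplying \eqref{eq:w} by $P-c$ and using Young's inequality,
\[
\frac d{dt}F(w)\le-\frac12D+\int\frac{(a-a_0)^2}w\abs{\grad w}^2+C\norm w_1+CU .
\]
Recall that $a=m(w+v+\varepsilon)^{m-1}$ with $v+\varepsilon\le1$. Where $w\le1$ we have $0\le a-a_0\le a\le4$. Where $w\ge1$ we have $0\le a-a_0\le2w^{m-2}$ and $a\ge w^{m-1}$. In both cases
\[
\frac{(a-a_0)^2}w\le4a\Psi''(w).
\]
On the other hand, $-\Delta c_u\le u\le w+1$, so \eqref{ineq:Psi} gives
\begin{align*}
\frac d{dt}\int\Psi(w)&=-\int a\Psi''(w)\abs{\grad w}^2-\int\big(w\Psi'(w)-\Psi(w)\big)\Delta c_u+\int vw\Psi'(w)\\
&\le-\int a\Psi''(w)\abs{\grad w}^2+C\norm w_1 .
\end{align*}
Adding these estimates, $H'\le-\frac12D+C\norm w_1+CU$. By Lemma \ref{lem:two}, the last term is at most $\frac14D+C'\norm w_1$ when $\delta$ is small.
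\end{proof}

Fix $\theta=\frac{m-1}{4md}$, so that
\begin{equation}\label{def:theta}
(1-2\theta)\Big(1+\frac{m-1}{m(d-1)}\Big)>1 .
\end{equation}
We say that $(t,k,Y)$ is a \emph{controlled triple} if
\[
\int(u(t)-k)_+\,dx\le Y\qquad\text{and}\qquad\int(u(t)-k)_+^m\,dx\le Y^{1-\theta}.
\]

\begin{lemma}[Halving the concentrated mass]\label{lem:half}
Let $(t_0,k,Y)$ be controlled, with $t_0\le1/2$, $0<k\le1/4$ and $0<Y\le\delta$. Set $\tau=Y^{\theta/2}$. Then $(t_1,k+2\tau,Y/2)$ is controlled for some $t_1\in[t_0,t_0+\tau]$.
\end{lemma}
\begin{proof}
If $w(t_0)\equiv0$, take $t_1=t_0$. Otherwise we proceed in three steps, using throughout that $\norm{w(t)}_1\le2Y$ and that $\tau\le1/4$ for small $\delta$.

\emph{Step 1: the entropy.} Let $\langle x\rangle=(1+\abs x^2)^{1/2}$ and $w_\ast=Y\langle x\rangle^{-d-1}$. Then
\[
w\log_+(1/w)\le w\log(1/w_\ast)+w_\ast\lesssim w\big(Y^{-\theta}+\langle x\rangle^{2\theta}\big)+w_\ast .
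\]
By H\"older's inequality and $M_2(w)\le1$, the integral of the right side is $\lesssim Y^{1-\theta}$. Hence there is $C_0=C_0(d,m)\ge1$ such that
\begin{equation}\label{ineq:Hbounds}
-\tfrac12W-C_0Y^{1-\theta}\le H\le nU+16Y .
\end{equation}

\emph{Step 2: survival bounds $H$ from below.} We claim that
\begin{equation}\label{ineq:lower}
H(t)>-2C_0Y^{1-\theta}\qquad\text{for }t_0<t\le\tfrac34 .
\end{equation}
At any time at which $H\le-2C_0Y^{1-\theta}$, \eqref{ineq:Hbounds} gives $E\ge\abs H$. Since $Y/\abs H\le\delta^\theta$ is small, Lemma \ref{lem:two} then implies
\[
D\gtrsim\min\big(H^2/Y,\;1+H^2/\delta\big).
\]
The right side is at least $\min(Y^{1-2\theta},1)$, which is much larger than $Y$. Thus $H'\le-D/8$ at such times, by Lemma \ref{lem:H}. If \eqref{ineq:lower} failed, $H$ would decrease from then on and reach $-\infty$ within a time
\[
\lesssim\int_{Y^{1-\theta}}^\infty\Big(\frac Y{s^2}+\frac1{1+s^2/\delta}\Big)ds\lesssim\delta^\theta+\delta^{1/2}.
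\]
For small $\delta$ this time is less than $1/4$, whereas $H$ is finite on $(t_0,1]$. This proves \eqref{ineq:lower}.

\emph{Step 3: a time of small dissipation.} By \eqref{ineq:Hbounds} and the hypothesis, $\limsup_{t\searrow t_0}H(t)\lesssim Y^{1-\theta}$. Lemma \ref{lem:H} and \eqref{ineq:lower} then give $\int_{t_0}^{t_0+\tau}D\,dt\lesssim Y^{1-\theta}$. Choose $t_1\in(t_0,t_0+\tau]$ with $D(t_1)\lesssim Y^{1-3\theta/2}$. For small $\delta$ we have $D(t_1)\le1$, so Lemma \ref{lem:two} yields
\begin{equation}\label{ineq:good}
E+J\lesssim Y^{1-3\theta/4}\qquad\text{at time }t_1 .
\end{equation}
By \eqref{ineq:v}, $v(t_1)\le k+\tau$, and so $(u(t_1)-k-2\tau)_+\le(w(t_1)-\tau)_+$. The required $L^m$ bound follows from \eqref{ineq:good}, since $CY^{1-3\theta/4}\le(Y/2)^{1-\theta}$ for small $\delta$.

It remains to bound the mass. Where $w>\tau$ we have $c+g\ge P\ge2\tau^{m-1}$. By \eqref{ineq:Sob}, Lemma \ref{lem:g} and Chebyshev's inequality,
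\[
\abs{\{w>\tau\}}\lesssim\Big(\frac W{\tau^{2(m-1)}}\Big)^{\frac d{d-2}}+\Big(\frac J{\tau^m}\Big)^{\frac d{d-1}}\lesssim\big(Y^{1-2\theta}\big)^{\frac d{d-1}} .
\]
Therefore
\[
\int(w(t_1)-\tau)_+\le U^{1/m}\abs{\{w>\tau\}}^{1-1/m}\lesssim\big(Y^{1-2\theta}\big)^{1+\frac{m-1}{m(d-1)}} .
\]
By \eqref{def:theta}, this is at most $Y/2$ when $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
By \eqref{hyp} there is $t_0\le1/4$ with $\norm{u(t_0)}_m^m\le4\delta\le\delta^{1-\theta}$. Thus $(t_0,1/8,\delta)$ is controlled. Let $Y_j=2^{-j}\delta$, and take $\delta$ so small that $\sum_jY_j^{\theta/2}\le1/16$. Lemma \ref{lem:half} produces controlled triples $(t_j,k_j,Y_j)$ with $k_j\le1/4$ and $t_j\nearrow t_\infty\le1/2$. By continuity in $L^1$ we obtain $u(t_\infty)\le1/4$. Hence $u\le1$ on $[1/2,1]$ by \eqref{ineq:ODE}.

What remains is the usual smoothing argument. On $[1/2,1]$, the function $\tilde u=e^{1/2-t}u$ satisfies
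\[
\tilde u_t\le\grad\cdot(a\grad\tilde u)-\grad c_u\cdot\grad\tilde u-\kappa c_u\tilde u,
\]
and $\Delta c_u\le\kappa c_u$. So for $\ell>0$ and $z=(\tilde u-\ell)_+$, the norm $\norm z_1$ is non-increasing and $\frac d{dt}\norm z_2^2\le-2\ell^{m-1}\norm{\grad z}_2^2$. Nash's inequality gives
\[
\norm{z(s+\tau)}_2^2\lesssim(\ell^{m-1}\tau)^{-d/2}\norm{z(s)}_1^2 .
\]
For $L>0$ let $\ell_j=(2-2^{-j})L$, $s_j=1-2^{-j-1}$ and $N_j=\norm{(\tilde u(s_j)-\ell_j)_+}_1$. Then $N_0\le M$ and
\[
N_{j+1}\le\frac{\norm{(\tilde u(s_{j+1})-\ell_j)_+}_2^2}{\ell_{j+1}-\ell_j}\le C^{j+1}L^{-1/(2\beta)}N_j^2 .
\]
If $L$ is a large enough multiple of $M^{2\beta}$, then $N_j\to0$, and hence $\tilde u(1)\le2L$.
\end{proof}

\section{Decay and Intermediate Asymptotics}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Let $\delta_1>0$ be small. If $C_\ast$ is large, then for every $T\ge T_\ast$ the rescaled solution \eqref{def:scaling} satisfies $\norm{u_T(0)}_1+M_2(u_T(0))\le\delta_1$.

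Suppose that $T_+>T_\ast$ and let $T\in[T_\ast,T_+)$. Then $u_T$ exists beyond time $1$, and $\int_0^1\norm{u_T}_m^m\,dt\lesssim\delta_1^{1/2}$ by Lemma \ref{lem:apriori}. Choose non-negative data in $C_c^\infty$ which are bounded in $L^\infty$ and converge to $u_T(0)$ in $L^1((1+\abs x^2)dx)$. Let $u^j$ be the corresponding solutions of \eqref{eq:reg}, with $\varepsilon_j\to0$ and the rescaled value of $\kappa$. By Lemma \ref{lem:approx} in the appendix, for large $j$ they exist on $[0,1]$, are uniformly bounded, and converge to $u_T$ in $L^m((0,1)\times\Real^d)$. The kernel is attractive, so
\begin{equation}\label{ineq:M2reg}
\frac d{dt}M_2(u^j)\le2d\int\big((u^j+\varepsilon_j)^m-\varepsilon_j^m\big)\lesssim\norm{u^j}_m^m+\norm{u^j}_1 .
\end{equation}
Hence $u^j$ satisfies \eqref{hyp} if $\delta_1$ is small and $j$ is large. Applying Proposition \ref{prop:reg} and letting $j\to\infty$,
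\[
T\norm{u(T)}_\infty=\norm{u_T(1)}_\infty\lesssim\big(MT^{1-\qb}\big)^{2\beta}=M^{2\beta}T^{1-d\beta}.
\]
After enlarging $C_\ast$, this is \eqref{ineq:decay} at time $T$. It also shows that $T\norm{u(T)}_\infty\le1$ when $\delta_1$ is small. The bound \eqref{ineq:ODE} holds for weak solutions as well (see the appendix), so $T_+\ge2T$. Since $T\in[T_\ast,T_+)$ was arbitrary, $T_+=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:IA}]
A global solution is bounded on $[0,T_\ast]$. By Theorem \ref{thm:decay} it therefore satisfies $\norm{u(t)}_\infty\le C(u_0,\kappa)(1+t)^{-d\beta}$ for all $t\ge0$.

Theorems 2 and 3 of \cite{Bedrossian} state the following for admissible kernels, which include ours, and $1\le m<2-2/d$. Any global solution with this decay satisfies the estimate of Theorem \ref{thm:IA} with $\sigma=1$ if $\K\in W^{1,1}$. If instead $\grad\K=O(\abs x^{1-d})$ at infinity, it satisfies the estimate with $\sigma=\min(1,d-\beta^{-1}-\epsilon)$ for every $\epsilon>0$. The first case covers $\kappa>0$. The second covers $\kappa=0$, since $d-\beta^{-1}=d(2-m)-2$.
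\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
Suppose that $T_+(u_0)=\infty$ and $u_0^j\to u_0$ in $X$. By Lemma \ref{lem:approx}, for large $j$ we have $T_+(u_0^j)>T_\ast(u_0)+1\ge T_\ast(u_0^j)$. Theorem \ref{thm:decay} gives $T_+(u_0^j)=\infty$, which proves (i).

As $\lambda\to0$ we have $T_\ast(\lambda\varphi)\to0$, while $T_+(\lambda\varphi)\ge(\lambda\norm\varphi_\infty)^{-1}$. Hence $\lambda_\ast>0$. For large $\lambda$ we have $F(\lambda\varphi)<0$, because $m<2$. Since $d\le(d-2)n$, \eqref{ineq:EDI}, \eqref{ineq:Poh} and \eqref{eq:virial} give $\frac d{dt}M_2(u)\le2(d-2)F(\lambda\varphi)$, so the solution cannot be global. Thus $\lambda_\ast<\infty$. By (i), the set of $\lambda>0$ for which blow up occurs is closed in $(0,\infty)$, and so it contains $\lambda_\ast$.
\end{proof}

\section{Appendix}
We record a consequence of the local theory. Here \eqref{eq:reg} with $\varepsilon=0$ means \eqref{eq:PKS}.

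\begin{lemma}[Approximation]\label{lem:approx}
Let $u_0\in X$ and $T<T_+(u_0)$. Let $u_0^j$ be bounded in $X$ with $u_0^j\to u_0$ in $L^1$, and let $0\le\varepsilon_j\to0$, where $u_0^j\in C_c^\infty$ if $\varepsilon_j>0$. Then for large $j$ the corresponding solutions $u^j$ of \eqref{eq:reg} exist on $[0,T]$ and are uniformly bounded. They converge to $u$ in $L^p((0,T)\times\Real^d)$ for $1\le p<\infty$, and weakly in $L^2(\Real^d)$ uniformly in time.
\end{lemma}
\begin{proof}
Suppose first that the $u^j$ are uniformly bounded on some interval $[0,T']$. The basic energy estimate bounds $\grad(u^j+\varepsilon_j)^m$ in $L^2_{t,x}$ and $\partial_tu^j$ in $L^2_tH^{-1}_x$, and \eqref{ineq:M2reg} bounds the second moments. By the usual compactness argument, a subsequence converges in the stated senses to a weak solution of \eqref{eq:PKS}. This limit is $u$, by uniqueness \cite{BRB}. Since $\grad\K$ can be approximated in $L^1+L^\infty$ by test functions, we also have $\grad\K\ast u^j\to\grad\K\ast u$ uniformly on $[0,T']\times\Real^d$. Applied to smooth approximations, this argument shows that \eqref{ineq:ODE} holds for weak solutions.

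In general, let $B=1+\sup_{[0,T]}\norm{\grad\K\ast u}_\infty$, and let $[0,T_j]\subset[0,T]$ be the maximal interval on which $\norm{\grad\K\ast u^j}_\infty\le B$. The Alikakos iteration for equations with bounded drift \cite{Kowalczyk,CalvezCarrillo} gives $u^j\le L$ on $[0,T_j]$. Here $L$ depends on $B$, $T$ and the $L^1\cap L^\infty$ bounds of the data, but not on $j$. By \eqref{ineq:ODE}, $u^j\le2L$ up to time $T_j+1/(2L)$.

Along any subsequence with $T_j\to T''$, the first paragraph applies with $T'=\min(T,T''+1/(4L))$. The drifts are then smaller than $B$ on $[0,T']$ for large $j$, which forces $T_j=T$.
\end{proof}

\end{document}
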